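# A diffusion law for resonance-induced dispersion in three-dimensional laminar flow

Claude

*Autonomous unpublished manuscript*

We prove that resonance-induced dispersion is asymptotically a diffusion, in a class of steady and time-periodic incompressible flows with two actions and one angle. When particles are scattered by an isolated resonance under a perturbation of size $\varepsilon$, their adiabatic invariant converges on the time scale $\varepsilon^{-2}$ to a diffusion process with an explicit coefficient. Only the initial position is random: we assume neither molecular diffusion nor independence of successive passages through resonance. We apply the result to Liouvillian maps and to biaxial unsteady spherical Couette flow. We also obtain the diffusion limit of the slow–fast standard map at the exponent relevant to resonance scattering, outside narrow windows of the parameter.

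## 1. Introduction

In a nearly integrable three-dimensional flow with two slow velocity components, a passive scalar circulates quickly around a closed curve that itself drifts slowly. Averaging over the fast motion gives an adiabatic invariant $H$, whose level surfaces would confine the particle if averaging were valid everywhere. It fails on resonant surfaces, and each passage through one changes $H$ by an amount of order $\varepsilon^{1/2}$, where $\varepsilon$ is the size of the perturbation.

Piro & Feingold (1988) found that these jumps spread the trajectories of volume-preserving (Liouvillian) maps at a rate of order $\varepsilon^2$. Cartwright, Feingold & Piro (1996), hereafter CFP, exhibited this *resonance-induced dispersion* in a realizable flow between two spheres. They argued, from averaging and numerical evidence, that it carries particles across all the adiabatic surfaces that meet a resonance. Mezić (2001) studied the break-up of these surfaces. Vainchtein, Neishtadt & Mezić (2006), building on Neishtadt (1999), calculated the jump in steady flows and proposed a diffusion equation for its cumulative effect; see also Vainchtein, Widloski & Grigoriev (2007). That equation rests on treating the phases at successive passages as independent.

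Rigorous results stop short of the diffusive time scale. Each passage stretches the fluid by a factor of order $L=\varepsilon^{-1/2}$, and diffusion requires $L^2$ passages.

- Dolgopyat (2012) proved a law of large numbers for resonances with capture, over a number of passages of order $L$.
- Blumenthal, De Simoi & Zhang (2020) proved a central limit theorem for $o(L^{1/4})$ iterates of the standard map, the simplest model of scattering. They singled out $L^2$ iterates as the physical case, which their method does not reach.
- Dolgopyat, Fayad & Okunev (2026) obtained finite-time limit theorems for periodically repeated random maps, with resonance crossing as a motivation.
- The recent proofs of positive metric entropy for the standard map (OpenAI 2026; Slijepčević 2026) concern Lyapunov exponents rather than transport.

To our knowledge, no diffusion law over $L^2$ passages has been proved, either for a flow or for the standard map.

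We prove one here. We show that the deterministic motion has the same statistics as a motion with extremely weak noise, and then analyse the noisy motion by an energy estimate. Several of our tools have a history. The description of hyperbolicity by a tridiagonal matrix is that of Aubry, MacKay & Baesens (1992). Weak noise was used to control the standard map by Blumenthal, Xue & Young (2017). The energy method is in the spirit of Kipnis & Varadhan (1986). Our grid of stable and unstable curves is a version of Hopf's argument, and a related grid appears in the two entropy papers.

In §2 we prove the diffusion law for the area-preserving maps that describe successive passages. In §3 we reduce three-dimensional flows to these maps and treat two examples, and in §4 we discuss the scope of the result.

## 2. Diffusion in resonance-crossing maps

A passage through resonance kicks the adiabatic invariant, and the flight to the next passage shears the phase. Let $L$ be large, $\delta=1/L$ and $\mathbb T=\mathbb R/\mathbb Z$. We consider a periodic sequence $T_{n+m}=T_n$ of area-preserving maps of the cylinder of points $x=(\theta,h)\in\mathbb T\times\mathbb R$:

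$$h'=h+\delta f_n(\theta,h'),\qquad \theta'=\theta+L^2\Phi_n(h')-\delta\,\partial_hU_n(\theta,h'),\qquad f_n=\partial_\theta U_n. \tag{2.1}$$

Along an orbit $x_{n+1}=T_nx_n$ we call $n$ a *site*. Its *clearance* $d_n$ is $L$ times the distance from $\theta_n$ to the nearest critical point of $f_n(\cdot,h_n)$. We fix a compact interval $\mathcal H$ and assume the following.

**(A1)** $U_n$ and $\Phi_n'$ are bounded in $C^6$ uniformly in $L$, and $f_n\to f_n^0$ uniformly as $L\to\infty$. For some $c>0$, $|\Phi_n'|\ge c$ and $|\partial_\theta f_n|+|\partial_\theta^2f_n|\ge c$.

**(A2)** For some $\kappa\in(0,1/10]$ and every $n$, the points $x_n\in\mathbb T\times\mathcal H$ with $d_{n-1},d_n,d_{n+1}\le L^\kappa$ have area $o(L^{-2})$.

To accommodate unsteady flows we allow $C^1$ perturbations, periodic in the angles, of the form

$$x_{n+1}=T_nx_n+e_n(x_0,\dots,x_n),\qquad |e_n|+\sum_k|\partial e_n/\partial x_k|\le L^{-20}. \tag{2.2}$$

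**Theorem 1.** *Assume (A1) and (A2). Let $x_0$ have a probability density $\rho$ supported in $\mathbb T\times\mathcal H$, bounded uniformly in $L$ and with Lipschitz constant $O(L^3)$, and suppose that the law of $h_0$ converges. Then for the system (2.2) the process $u\mapsto h_{\lfloor uL^2\rfloor}$, stopped on leaving $\mathcal H$, converges in law to the similarly stopped diffusion with generator*

$$\mathcal L=\frac1m\,\partial_h(D\,\partial_h),\qquad D(h)=\frac12\sum_{n=1}^m\int_0^1(f_n^0)^2\,d\theta .$$

**Corollary.** *Consider the map $h'=h+L^{-1}\sin2\pi\theta$, $\theta'=\theta+L^2h'$ with any fixed initial probability density. Fix $\gamma\in(0,1)$ and let $L\to\infty$ with $\operatorname{dist}(2L,\mathbb Z)\ge L^{\gamma-1}$. Then $h_{\lfloor uL^2\rfloor}-h_0$ converges in law to Brownian motion of variance $u/2$.*

*Proof.* Here $\theta_{n+1}-2\theta_n+\theta_{n-1}=L\sin2\pi\theta_n$. If the three clearances are at most $L^\kappa$, the left side is within $O(L^{\kappa-1})$ of $\frac12\mathbb Z$ and the right side is $\pm L+O(L^{2\kappa-1})$. The set in (A2) is therefore empty for $\kappa<\gamma/2$. Approximate the density in $L^1$ by smooth ones of compact support, and take $\mathcal H$ arbitrarily large. ∎

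This is the case $\alpha=1$ of Blumenthal *et al.* (2020), whose theorem requires $\alpha>8$. The excluded windows of $L$ have vanishing relative measure.

The rest of this section proves Theorem 1. We write $\lesssim$ and $\asymp$ for bounds with constants independent of $L$. We fix $u_0>0$ and put $N=\lfloor u_0L^2\rfloor$ and $\Lambda=L^{\kappa/4}\le L^{1/40}$. A site is *critical* if $d_n\le\Lambda$, and *irregular* if $d_n\le L^{3/4}$. Areas of events refer to a fixed bounded range of $h$.

### 2.1. *Orbits with prescribed endpoints*

We allow $T_n$ to be followed by a shift of $h$ by a constant $\xi_{n+1}$, with $|\xi_{n+1}|\le L^{-20}$. All estimates are uniform in these shifts.

Lift the angles to $\mathbb R$. The second equation in (2.1) determines $k_n=h'$ as a function of $(\theta_n,\theta_{n+1})$, with first derivatives $O(\delta^2)$ and second derivatives $O(\delta^3)$. Orbits are the solutions of

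$$L^2(k_{n-1}-k_n)+Lf_n(\theta_n,k_n)=-L^2\xi_n. \tag{2.3}$$

The derivative of the left sides with respect to the angles is a symmetric tridiagonal matrix $J$, with $J_{n,n+1}=-b_n$ and $J_{nn}=V_n$, where

$$b_n=\frac{1-\delta\,\partial_hf_n}{\Phi_n'-\delta^3\partial_h^2U_n},\qquad V_n=L\,\partial_\theta f_n(\theta_n,k_n)+O(1). \tag{2.4}$$

Both $b_n$ and the $O(1)$ term have gradient $O(\delta)$. Thus $|b_n|\asymp1$, $\partial V_n/\partial\theta_n=L\partial_\theta^2f_n+O(\delta)$ and $\partial V_n/\partial\theta_{n\pm1}=O(\delta)$. At a non-critical site $|V_n|\asymp d_n$.

Let $J_{(i,j)}$ be the restriction of $J$ to the sites $i<n<j$. The linearized recurrence gives $\partial\theta_j/\partial h_i=L^2\det J_{(i,j)}/(b_i\cdots b_{j-1})$, so the area element is

$$d\theta_i\,dh_i=\delta^2\,\frac{|b_i\cdots b_{j-1}|}{|\det J_{(i,j)}|}\,d\theta_i\,d\theta_j. \tag{2.5}$$

A *slab* at site $n$ is a set on which $h_n$ ranges over an interval of length $\delta^2$.

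**Lemma 1.** *Let $j-i>0$ be bounded, and fix a slab at site $i+1$. Its orbits with $\theta_i\in[0,1)$ and no critical site strictly between $i$ and $j$ can be divided into weighted branches such that:*

*(a) two orbits of one branch satisfy $|\theta_n-\theta_n'|\le\max(|\theta_i-\theta_i'|,|\theta_j-\theta_j'|)$ for $i<n<j$;*

*(b) on a branch, $\theta_j$ lies in a unit interval, and the normalized area of the slab has density $\lesssim$ the weight in the coordinates $(\theta_i,\theta_j)$;*

*(c) the weights sum to $O(1)$, and the branches with $p$ irregular sites between $i$ and $j$ have total weight $O(\Lambda^{-p})$.*

*The same holds with time reversed, for a slab at site $j$.*

*Proof.* Throughout the stretch $h_n=h_*+O(\delta)$ for a fixed $h_*$, so measuring clearances with $f_n(\cdot,h_*)$ changes them by $O(1)$. For $\ell=\Lambda/2,\Lambda,2\Lambda,\dots$, a *cell of size $\ell$* is a maximal interval on which this clearance lies in $[\ell,2\ell)$. There are $O(1)$ such cells per period, each of length $O(\ell/L)$. On each, $V_n$ has fixed sign and $|V_n|\asymp\ell$.

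A branch is specified by the cells containing $\theta_{i+1},\dots,\theta_{j-1}$ and by the integer part of $\theta_j$. Its weight is $\prod\ell_n^{-1}$.

Subtract (2.3) for two orbits and average $J$ along the segment joining them, on which $k_n=h_*+O(\delta)$. The differences $\Delta_n=\theta_n-\theta_n'$ satisfy

$$\bar b_n\Delta_{n+1}=\bar V_n\Delta_n-\bar b_{n-1}\Delta_{n-1}.$$

Within a branch this system is diagonally dominant, which gives (a). Then (2.5) gives (b).

The slab confines $\theta_{i+1}$ to a bounded interval. By the last display, the cells up to site $n$ confine $\theta_{n+1}$ to an interval of length $O(1+\ell_n^2/L)$. Branches with given sizes therefore have total weight $\lesssim\prod(1/\ell_n+\ell_n/L)$. Each factor sums to $O(1)$ over all sizes, and to $O(1/\Lambda)$ over sizes $\lesssim L^{3/4}$. This gives (c). ∎

We draw two consequences. Taking $j$ to be the first irregular site shows that, for a bounded number of sites following or preceding a slab,

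$$\text{the fraction of the slab with an irregular site is }O(L^{-1/4}). \tag{2.6}$$

Taking $i$ and $j$ to be successive critical sites shows that, in a stretch of bounded length,

$$\text{the area of the orbits with two critical sites is }O(\Lambda^2/L^2). \tag{2.7}$$

### 2.2. *Folds*

A typical orbit meets many critical sites in $N$ steps, and there its stretching may be undone by folding. We show that this almost never makes $J$ nearly singular.

Suppose that $i$ is the only critical site strictly between $a$ and $c$. Eliminating the other sites from $J_{(a,c)}$ leaves the number

$$W=V_i-y_{i+1}-y_{i-1}.$$

Here $y_c=0$ and $y_n=b_{n-1}^2/(V_n-y_{n+1})$ for $i<n<c$, and $y_{i-1}$ is defined symmetrically from $a$. All the $y_n$ are $O(1/\Lambda)$.

**Lemma 2.** *Let $c-a$ be bounded and $\lambda\le1$. The event that $i$ is the only critical site between $a$ and $c$ and that $|W|\le\lambda$ has area $O(\lambda/L)$. If in addition $a$ or $c$ is critical, the area is $O(\lambda\Lambda/L^2)$.*

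*Proof.* For two such orbits put $t_n=|\theta_{n-1}-\theta_{n-1}'|+|\theta_n-\theta_n'|$. We claim that, for a large constant $C$,

$$|y_n-y_n'|\le CLt_n/\Lambda\qquad(i<n\le c). \tag{2.8}$$

We use downward induction. The claim is immediate if $t_n\ge1/L$. Otherwise regard $V_n$ as a function of $(\theta_{n-1},\theta_n)$. Its gradient is $O(L)$, so it changes by $O(1)$ along the segment joining the two points, and hence $t_{n+1}\lesssim|V_n|t_n$. It follows that

$$|y_n-y_n'|\lesssim\delta t_n+\frac{Lt_n+CLt_{n+1}/\Lambda}{V_n^2}\lesssim\frac{(1+C)Lt_n}{\Lambda^2},$$

which closes the induction for large $L$. The same argument applies to the left of $i$.

Now take two orbits of the event in the same branch from $i$ to $c$, with the same $\theta_c$, and with $\theta_i,\theta_i'$ near the same critical point. Put $t=|\theta_i-\theta_i'|$. Lemma 1(a) gives $|\theta_{i+1}-\theta_{i+1}'|\le t$, so $|V_i-V_i'|\asymp Lt$ by (A1). Both $V_i$ and $V_i'$ are $O(1)$. Hence $t\lesssim1/L$ and $V_i=O(1)$ along the joining segment, so that $|\theta_{i-1}-\theta_{i-1}'|\lesssim t$. By (2.8),

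$$2\lambda\ge|W-W'|\gtrsim Lt .$$

For each branch and each $\theta_c$, the angle $\theta_i$ is thus confined to a set of length $O(\lambda/L)$. If $c$ is critical, $\theta_c$ is also confined to a set of length $O(\Lambda/L)$. We sum over branches by Lemma 1. If $a$ is critical we reverse time. ∎

Let $N'$ be the smaller of $N$ and the first $n$ with $h_n\notin\mathcal H$.

**Lemma 3.** *For $x_0\in\mathbb T\times\mathcal H$ outside a set of area $o(1)$, the unperturbed orbit satisfies $\|J_{(0,N')}^{-1}\|\lesssim L^2$ in the maximum norm.*

*Proof.* Choose a constant $K$ with $\Lambda^{K}\ge L^3$. We discard the orbits for which one of the following occurs at a site $i<N'$:

1. $d_{i-1},d_i,d_{i+1}\le\Lambda^4$;
2. $i$ and $i+1$ are critical and $|V_iV_{i+1}-b_i^2|\le\Lambda^{-2}$;
3. the first event of Lemma 2, with $\lambda=2L^{-2}$ and some $a,c$ within $K$ of $i$;
4. the second event of Lemma 2, with $\lambda=2\Lambda^{-2}$ and some $a,c$ within $K$ of $i$.

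Each has area $o(L^{-2})$. For the first this is (A2), and for the last two it is Lemma 2. For the second, a slab at site $i+1$ meets $O(1)$ rectangles in $(\theta_i,\theta_{i+1})$ on which both sites can be critical. On each, $b_i$ varies by $O(\delta)$, and the map to $(V_i,V_{i+1})$ is injective with Jacobian $\asymp L^2$. The admissible values of $(V_i,V_{i+1})$ are $O(\Lambda)$ and fill an area $O(\Lambda^{-2}\log\Lambda)$, as required. Since the maps preserve area, the union over $i$ has area $o(1)$.

For a remaining orbit, eliminate the non-critical sites from $J_{(0,N')}$. Their block has an inverse of norm $O(1/\Lambda)$, so it suffices to invert the reduced matrix on the critical sites. This matrix is tridiagonal. Its diagonal entries are the numbers $W$, with $a$ and $c$ the neighbouring critical sites or the endpoints. Moving $a$ and $c$ to within distance $K$ changes $W$ by $O(L^{-3})$. The entry joining successive critical sites $i<j$ is $\pm b_i\cdots b_{j-1}/\det J_{(i,j)}$.

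By condition 1, critical sites occur singly or in adjacent pairs, and two such groups are separated by a site of clearance greater than $\Lambda^4$. The entries joining different groups are therefore $O(\Lambda^{-4})$. They are $O(L^{-3})$ if the groups are more than $K$ apart. There are three kinds of group.

- A single site with another critical site within distance $K$ has $|W|\ge\Lambda^{-2}$, by condition 4.
- Any other single site has $|W|\ge L^{-2}$, by condition 3.
- A pair has both outer neighbours of clearance greater than $\Lambda^4$. Its block therefore differs by $O(\Lambda^{-4})$ from the corresponding block of $J$, whose inverse is $O(\Lambda^3)$ by condition 2.

Multiplying each block row by the inverse of its diagonal block gives the identity plus a matrix of norm $o(1)$. These inverses are all $O(L^2)$. ∎

### 2.3. *Shadowing*

**Lemma 4.** *Start the unperturbed system and a system (2.2) with the same density $\rho$. They can be coupled so that, with probability $1-o(1)$, they have the same $N'$ and differ by $O(L^{-16})$ up to that time. The estimate is uniform in the perturbation.*

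*Proof.* Take $x_0$ as in Lemma 3. Discard also the orbits for which some $h_n$ with $n\le N$ lies within $L^{-3}$ of an end of $\mathcal H$; their area is $O(1/L)$. On sequences $X=(x_0,\dots,x_{N'})$ define

$$\mathcal F(X)=\big(\theta_0,\ \theta_{N'},\ (x_{n+1}-T_nx_n)_{n<N'}\big).$$

Eliminating the variations of $h_n$ reduces the equation $D\mathcal F\,\Delta X=r$ to $J_{(0,N')}\Delta\theta=O(L^2|r|)$. Hence $\|D\mathcal F^{-1}\|\lesssim L^4$ at our orbit. The Lipschitz constant of $D\mathcal F$ is $O(L^2)$, so $\mathcal F$ is injective within distance $L^{-7}$ of the orbit.

Let $\mathcal F_e$ be the corresponding map for (2.2). The contraction principle gives a solution of $\mathcal F_e(X')=\mathcal F(X)$ with $|X'-X|\lesssim L^{-16}$. This is a perturbed orbit with the same $\theta_0$, $\theta_{N'}$ and $N'$.

The map $x_0\mapsto x_0'$ is injective. Indeed, two orbits with the same image have the same $N'$ and the same value of $\mathcal F$, and they lie within $O(L^{-16})$ of each other.

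Both systems determine $x_{n+1}$ explicitly from earlier points, so in each the determinant of $D\mathcal F$ or $D\mathcal F_e$ is $\pm\partial\theta_{N'}/\partial h_0$. Since $\theta_0$ and $\theta_{N'}$ are preserved, the Jacobian of $x_0\mapsto x_0'$ is the ratio of these determinants. The matrix $D\mathcal F(X)^{-1}D\mathcal F_e(X')$ has dimension $O(L^2)$ and is within $O(L^{-10})$ of the identity, so the ratio is $1+O(L^{-8})$. Also $\rho(x_0')=\rho(x_0)+o(1)$. The law of $x_0'$ is therefore within $o(1)$ of $\rho$ in total variation. ∎

It now suffices to prove Theorem 1 for any one perturbation, or for a random one. We take the shifts $\xi_n$ to be independent and uniform on $[-L^{-20},L^{-20}]$.

### 2.4. *Nearly invariant densities*

The following estimate takes the place of the random-phase assumption.

**Lemma 5.** *Let $v_n=v_{n+m}$ be uniformly bounded functions on the cylinder with $|\partial_hv_n|\lesssim L^{20}$. Fix the shifts, let $x_n$ be the orbit through $x_0=x$, and put*

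$$v^\pm(x)=v_{\pm50}(x_{\pm50}),\qquad R(x)=\sum_{|n|\le K'}|v_{n+1}(x_{n+1})-v_n(x_n)|,$$

*where $K'$ is a sufficiently large constant. If $G$ is bounded in $C^2$ and supported in a fixed compact set, then*

$$\Big|\int v^-\,\partial_\theta G\,dx\Big|\lesssim L^{-1/8}\big(\|R\|_2+\Lambda/L\big).$$

*Proof. Past and future curves.* Suppose that none of the sites $-49,\dots,-1$ is irregular. Hold $\theta_{-50}$ fixed and move $\theta_0$ through $[0,1)$, solving (2.3) by the implicit function theorem. Diagonal dominance gives $d\theta_n/d\theta_0=O(L^{-3|n|/4})$. Each $V_n$ therefore changes by a relative amount $O(L^{-1/2})$, and the continuation does not break down.

We call the resulting graph over $\theta_0$ a *past curve*. On it $h_0$ varies by $O(\delta^2)$. Its preimage at site $-50$ is a segment of length $O(L^{-30})$ at constant angle, so $v^-$ varies on it by $O(L^{-10})$. Past curves that meet coincide. By (2.5), the area on their union $\mathcal G_0$ is

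$$(1+O(L^{-1/2}))\,d\theta_0\,d\nu^-,\qquad d\nu^-\asymp\delta^2\,d\theta_{-50}/|\det J_{(-50,0)}|,$$

where $\nu^-$ is a measure on the curves. By (2.6), $\mathcal G_0$ fills all but a fraction $O(L^{-1/4})$ of each slab.

Holding $\theta_{50}$ fixed instead gives *future curves*, with a measure $\nu^+$. On these $k_0$ varies by $O(\delta^2)$ and $v^+$ by $O(L^{-10})$. They fill the same fraction of each slab at site $1$.

*One window.* A *window* is a strip $S=\{|h-h_*|\le c_0\delta/2\}$, where $c_0$ is a small constant. Choose an interval of angles on which $|\partial_\theta f_0(\cdot,h_*)|\asymp1$ and on which $f_0(\cdot,h_*)$ covers an interval $[f_*-4c_0,f_*+4c_0]$. The future curves with $|k_0-h_*-\delta f_*|\le c_0\delta$ have $\nu^+$-measure $\asymp\delta$. Let $c_{0,S}$ be the mean of $v^+$ over them.

Each of these curves crosses each past curve that meets $S$ exactly once in the chosen interval, namely where $k_0-h_0=\delta f_0(\theta_0,k_0)$. There $|V_0|\asymp L$, so

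$$|\det J_{(-50,50)}|\asymp L\,|\det J_{(-50,0)}|\,|\det J_{(0,50)}| .$$

By (2.5), the area on the set of crossings is $\asymp L\,d\nu^-d\nu^+$. At every point $|v^--v^+|\le R$ and $|v^--v_0|\le R$. Jensen's inequality therefore gives the case $j=0$ of

$$\int_{S\cap\mathcal G_j}|v_0-c_{j,S}|^2\,dx\lesssim r_S. \tag{2.9}$$

Here $r_S$ is the integral of $R^2+L^{-20}$ over an $O(\delta)$ neighbourhood of $S$. The same construction at site $j$ gives $\mathcal G_j$, $c_{j,S}$ and (2.9) for every multiple $j$ of $m$ in $[0,K'-50]$.

*Joining the windows.* If $S$ and $S'$ overlap by at least half, then $S\cap S'\cap\mathcal G_j\cap\mathcal G_{j'}$ has area $\gtrsim\delta$. Hence $\delta|c_{j,S}-c_{j',S'}|^2\lesssim r_S$. By chaining, this also holds for windows a distance $O(\delta)$ apart.

Suppose that $x_j\notin\mathcal G_j$ for all our $j$. Then every run of $50+m$ sites in $[0,K'-50]$ contains an irregular site. Either two of the sites in this range are critical, or a stretch free of critical sites contains $p$ irregular ones, where $p$ grows with $K'$. Choose $K'$ so that $\Lambda^p\ge L^2$. By (2.7) and Lemma 1(c), such points $x$ have area $O(\Lambda^2/L^2)$.

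For any other $x$ some $x_j$ lies in $\mathcal G_j$, with $h_j=h_0+O(\delta)$ and $|v^-(x)-v_0(x_j)|\le R(x)$. Cover the support of $G$ by disjoint windows. Using (2.9) and the preservation of area, we obtain

$$\sum_S\int_S|v^--c_{0,S}|^2\,dx\lesssim\|R\|_2^2+\Lambda^2/L^2. \tag{2.10}$$

*Conclusion.* Define $g$ by replacing $\partial_\theta G$ by its conditional mean on each past curve that lies within one window, and leaving it unchanged elsewhere. These means are $O(L^{-1/2})$, and the unchanged part has area $O(L^{-1/4})$. Hence $\|g\|_2\lesssim L^{-1/8}$. Moreover $g$ has zero integral over each window, and $v^-$ is nearly constant on past curves, so

$$\int v^-\partial_\theta G\,dx=\sum_S\int_S(v^--c_{0,S})\,g\,dx+O(L^{-10}).$$

The Cauchy–Schwarz inequality and (2.10) finish the proof. ∎

### 2.5. *The diffusion limit*

With random shifts, $(n \bmod m,\,x_n)$ is a Markov chain on $m$ copies of the cylinder. Its transfer operator $\mathcal P$ preserves area. Let $\sigma\le N$ be any stopping time, and let $\rho_n\le\sup\rho$ be the density of $x_n$ on the event $n<\sigma$. Put

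$$U=\delta^2\sum_n\rho_n,\qquad v=\mathcal PU,$$

with $\rho_n$ placed on copy $n\bmod m$. We write $U^{(j)}$ and $v_j$ for the restrictions to copy $j$. Both functions are bounded, and $|\partial_hv|\lesssim L^{20}$ because of the last shift.

If $q$ is the density of the chain at time $\sigma$, then $v-U=\delta^2(q-\rho)$. Consequently $\|v-U\|_1\le2\delta^2$ and $\|v-U\|_2^2\lesssim\delta^2$. Averaging over the shift, we also have the energy estimate

$$\sum_{j=1}^{m}\mathbb E\int|U^{(j+1)}(x_{j+1})-U^{(j)}(x_j)|^2dx_j=2\int U(U-v)=2\delta^2\int U(\rho-q)\lesssim\delta^2 .$$

Hence $\mathbb E\|R\|_2^2\lesssim\delta^2$ in Lemma 5. Now $\|U-\mathcal P^{50}v\|_1\lesssim\delta^2$, and on copy $0$ we have $\mathcal P^{50}v=\mathbb Ev^-$. Applying the lemma to each copy gives

$$\Big|\int U^{(j)}\,\partial_\theta G\,dx\Big|\lesssim L^{-1/8}\Lambda\,\delta+\delta^2=o(\delta), \tag{2.11}$$

uniformly in $\sigma$.

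For smooth $\varphi(h)$ of compact support, (2.1) gives

$$\varphi(h_{n+1})-\varphi(h_n)=\delta\,\partial_\theta(U_n\varphi')+\tfrac12\delta^2\partial_h(f_n^2\varphi')+O(\delta^3),$$

with the right side evaluated at $x_n$. The first term and the oscillating part of the second have the form $\delta\,\partial_\theta G$. By (2.11), their sum over $n<\sigma$ has expectation $o(1)$. The mean part of the second term, summed over one period, is $m\delta^2(\mathcal L\varphi+o(1))$. Therefore

$$Z_n=\varphi(h_n)-\delta^2\sum_{k<n}\mathcal L\varphi(h_k)\quad\text{satisfies}\quad\sup_\sigma|\mathbb E(Z_\sigma-Z_0)|\to0. \tag{2.12}$$

Let $M_n$ be the conditional expectation of $Z_N$ given the history up to time $n$. Stop when $M_n-Z_n$ first exceeds $a>0$, or at $N$ if it never does. By (2.12) the probability of exceeding $a$ is $o(1)/a$, and likewise for falling below $-a$. Thus $Z$ is uniformly close, in probability, to a bounded martingale.

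The conclusion is now the usual one for martingale problems (Ethier & Kurtz 1986, chapter 4). A wide cut-off $\varphi$ in (2.12) shows that $\max_n|h_n|$ is bounded in probability. The martingales for $\varphi$ and $\varphi^2$ give

$$\mathbb E(\varphi(h_{\sigma'})-\varphi(h_\sigma))^2\lesssim\eta+o(1)$$

for stopping times $\sigma\le\sigma'\le\sigma+\eta L^2$. These two facts are the tightness criterion of Aldous (1978). Every limit solves the martingale problem for $\mathcal L$, and that problem has a unique solution, since $D$ is bounded in $C^2$ and bounded away from zero. Stopping on exit from $\mathcal H$ is almost surely a continuous operation for this diffusion. With Lemma 4, this proves Theorem 1. ∎

## 3. Resonance-induced diffusion in two-action flows

### 3.1. *The diffusion law*

Consider a smooth divergence-free flow, of period one in $t$, with $I\in\mathbb R^2$ and $\theta\in\mathbb T$:

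$$\dot I=\varepsilon F(I,\theta,t;\varepsilon),\qquad\dot\theta=\omega(I)+\varepsilon F_3(I,\theta,t;\varepsilon). \tag{3.1}$$

Let $F_0(I,\theta)$ be the time average of $F$ at $\varepsilon=0$. Its average over $\theta$ is $\bar F=(\partial_2H,-\partial_1H)$, where $H$ is the adiabatic invariant.

For $h$ in a neighbourhood of a compact interval $\mathcal H$, let $\Gamma_h\subset\{H=h\}$ be a smooth family of closed orbits of $\bar F$, with periods $\mathcal T(h)$. We suppose that there is no net flux through the tori $\Gamma_h\times\mathbb T$, as is automatic when they enclose fluid. On these tori we make three hypotheses.

**(H1) The resonance is isolated.** Either the flow is steady, or the following holds for some $d\ge1$: the coefficient of $\varepsilon^k$ in the velocity is a trigonometric polynomial in $\theta$ of degree at most $kd$, and $|\omega|\le1/(2Md)$. Here $M$ is an absolute constant, fixed in §3.2.

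**(H2) The resonance scatters without capture.** The frequency $\omega$ vanishes at $m\ge2$ points of $\Gamma_h$. At the $j$th point, $\beta_j(\theta)=\nabla\omega\cdot F_0$ is non-zero for all $\theta$.

At that point let $\bar\beta_j$ be the mean of $\beta_j$, and put

$$\psi_j(\theta)=\int_0^\theta\frac{\beta_j}{\bar\beta_j},\qquad A_{jk}=\int_0^1(\nabla H\cdot F_0)\,e^{-2\pi ik\psi_j(\theta)}d\theta,$$

$$f_j^0(\psi,h)=\sum_{k\ne0}\frac{A_{jk}}{|k\bar\beta_j|^{1/2}}\exp\Big(2\pi ik\psi+\frac{i\pi}4\operatorname{sgn}k\bar\beta_j\Big). \tag{3.2}$$

Let $\Phi_j(h)$ be the time integral of $\omega$ along the orbit of $\bar F$ from the $j$th point to the next.

**(H3) Non-degeneracy.** The critical points of $f_j^0(\cdot,h)$ are non-degenerate, $\Phi_j'\neq0$, and any zeros of $(\Phi_{j+1}'/\Phi_j')'$ are of finite order.

**Theorem 2.** *Assume (H1)–(H3). Let the initial position have any fixed probability density supported on the tori with $h\in\mathcal H$. As $\varepsilon\to0$, the process $\tau\mapsto H(I(\tau/\varepsilon^2))$, stopped on leaving $\mathcal H$, converges in law to the similarly stopped diffusion with generator*

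$$\frac1{\mathcal T(h)}\,\partial_h\big(D(h)\,\partial_h\big),\qquad D(h)=\frac12\sum_{j=1}^m\sum_{k\ne0}\frac{|A_{jk}|^2}{|k\bar\beta_j|}. \tag{3.3}$$

### 3.2. *Reduction to the crossing maps*

We prove Theorem 2 with $\delta=\varepsilon^{1/2}$, working on a slightly enlarged interval $\mathcal H$.

*Removing the time dependence.* Suppose that the velocity is steady below order $\varepsilon^k$, where $k\le M$, and let $\tilde v$ be the part of the order-$k$ term with zero time average. We solve

$$(\partial_t+\omega\partial_\theta)Y^I=\tilde v^I,\qquad(\partial_t+\omega\partial_\theta)Y^\theta=\tilde v^\theta+Y^I\cdot\nabla\omega$$

for a vector field $Y$ with zero time average. The divisors are $l+n\omega$ with $l\ne0$ and $|n|\le Md$, and by (H1) they have modulus at least $1/2$. Taking the divergence shows that $\operatorname{div}Y=0$.

The time-one map of $-\varepsilon^kY$ preserves volume, removes $\tilde v$ and respects the bounds on degrees. It also leaves the time-averaged flux through the tori equal to zero, because a Lie bracket of divergence-free fields has no flux through a closed surface. After $M$ steps we have a steady flow with the same $F_0$, plus a remainder $O(\varepsilon^{M+1})$. We set the remainder aside until the last step.

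*Hamiltonian form.* Choose an angle $s$ that increases along each $\Gamma_h$ and for which the resonances are the curves $s=s_j$. Put $\mu=1/(\bar F\cdot\nabla s)$, so that the area element is $\mu\,dH\,ds$. On a resonance $\mu F_0\cdot\nabla s=\beta_j/\bar\beta_j>0$.

Let $\chi(I)\in[0,1]$ equal one near the resonances and be supported where $F_0\cdot\nabla s>0$ for all $\theta$. The substitution

$$I\mapsto I-\varepsilon(1-\chi)\,\omega^{-1}\partial_\theta^{-1}(F_0-\bar F)$$

replaces $F_0$ by $\bar F+\chi(F_0-\bar F)$. Now $\dot s>0$ everywhere, and we use $s$ as time.

Let $\varepsilon Q$ and $\varepsilon Q_H$ be the flux densities through the surfaces of constant $s$ and of constant $H$. Their means over $\theta$ are $\bar Q=1+O(\varepsilon)$ and $\bar Q_H=O(\varepsilon)$. Incompressibility and the absence of net flux show that

$$dh=\bar Q\,dH-\bar Q_H\,ds$$

defines a function $h=H+O(\varepsilon)$. With $\psi=\int_0^\theta Q/\bar Q$, the flux through a section is $\varepsilon\,d\psi\,dh$, and $dh/ds$ has zero mean in $\psi$. The motion is therefore Hamiltonian. Since $d\psi/ds=\varepsilon^{-1}\mu\omega+O(1)$ and $dh/ds=O(1)$, the Hamiltonian is

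$$\mathcal K=\varepsilon^{-1}\Omega(h,s)+\mathcal K_1(\psi,h,s;\varepsilon),\qquad w:=\partial_h\Omega=\mu\omega,$$

with $\mathcal K_1$ smooth up to $\varepsilon=0$. The function $w$ has simple zeros at the $s_j$, where $\partial_sw=\mu^2\bar\beta_j$.

*Averaging through the resonance.* Put $\varrho=\delta+\min_j|s-s_j|$. We say that a function is of *class $k$* if it and all its derivatives in $(\psi,h)$ have $l$th derivative in $s$ of size $O((\delta/\varrho)^k\varrho^{-l})$, for every $l\ge0$.

Suppose that $\mathcal K=\varepsilon^{-1}\Omega+Z(h,s)+B$, where $Z$ is of class $0$ and $B$ is of class $k$ with zero mean in $\psi$. Initially $k=0$. Change variables by the time-one map of the Hamiltonian

$$Y=\pm\frac{\varepsilon w}{w^2+\varepsilon}\,\partial_\psi^{-1}B,$$

which is $\delta$ times a function of class $k+1$. With the appropriate sign, $B$ is replaced by $\varepsilon B/(w^2+\varepsilon)$. Every other new term comes from $\partial_sY$, or is a derivative of $Y$ in $(\psi,h)$ times a function of class $0$. All these terms are of class $k+2$, and we move their mean into $Z$. After ten steps $B$ is of class $20$, and points have moved by $O(\delta^2/\varrho)$.

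Divide the circle of $s$ into arcs, one around each $s_j$. On the $j$th arc use the angle $\psi-\Theta_j$, where

$$\Theta_j=\int_{s_j}^s(\varepsilon^{-1}w+\partial_hZ)\,ds .$$

The Hamiltonian becomes $B$, with its angle shifted by $\Theta_j$. The $h$-derivatives of $\Theta_j$ are $O(\varrho^2/\delta^2)$, so this Hamiltonian has $C^9$ norm $O(\delta^2/\varrho^2)$, whose integral over the arc is $O(\delta)$.

The passage across the arc is thus a Hamiltonian map within $O(\delta)$ of the identity in $C^8$. It has a generating function $\delta U_j$ with $U_j$ bounded in $C^6$. Changing to the angle of the next arc adds $\Theta_j-\Theta_{j+1}=L^2\Phi_j(h)+O(1)$. We have arrived at (2.1), with $\Phi_j$ modified by $O(\delta^2)$ in every $C^k$ norm.

*The jump and the transit time.* We return to the variables preceding the averaging, which agree with the new ones to $O(\delta^2)$ at the ends of the arc. The jump in $h$ is $-\int\partial_\psi\mathcal K_1\,ds$. Along an orbit, with $\mathcal K_1$ normalized to have zero mean,

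$$\partial_\psi\mathcal K_1=\frac d{ds}\Big(\frac{\varepsilon\mathcal K_1}w\Big)+O\Big(\frac{\varepsilon}{w^2}\Big),$$

so the region $|s-s_j|>C\delta$ contributes $O(\delta/C)$.

In the remaining region put $z=\mu(s-s_j)/\delta$. If $\theta$ is the angle on entry to the arc, then $\psi=\theta+\frac12\bar\beta_jz^2+o(1)$ and $dh/ds=\mu\sum_kA_{jk}e^{2\pi ik\psi}+o(1)$. Letting $\delta\to0$ and then $C\to\infty$, Fresnel's integral shows that $f_j$ converges uniformly to (3.2). This is the classical scattering calculation (Neishtadt 1999; Vainchtein *et al.* 2006). Parseval's identity gives the $D$ of (3.3).

We extend $U_j$ and $\Phi_j'$ to all $h$ by composing with a smooth map of $\mathbb R$ into a neighbourhood of $\mathcal H$ that is the identity near $\mathcal H$. The convergence holds in $C^2$ by interpolation, so (A1) follows from (H3).

Finally $\varepsilon\,dt/ds=\mu/Q+O(\varepsilon)$, whose mean in $\psi$ is $\mu+O(\varepsilon)$. The same integration by parts shows that one circuit takes a time $(\mathcal T(h)+O(\delta))/\varepsilon$.

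*Verification of (A2).* Fix critical points $c_-(h),c_0(h),c_+(h)$ of $f_{n-1},f_n,f_{n+1}$, and let $k(h)$ solve $k=h+\delta f_n(c_0(h),k)$. Suppose that the three angles lie within $O(L^{\kappa-1})$ of these points. With $h=h_n$ we then have $h_{n+1}=k(h)+O(L^{2\kappa-3})$, and

$$X(h):=L^2\Phi_{n-1}(h)+c_--c_0\in\mathbb Z+O(L^{\kappa-1}),$$

$$Y(h):=L^2\Phi_n(k(h))+c_0-c_+\in\mathbb Z+O(L^{2\kappa-1}).$$

There are $O(L^2)$ possible integers $l$ near $X$. Each contributes an area $O(L^{2\kappa-4})$, and it contributes only if $y(l)=Y(X^{-1}(l))$ is within $O(L^{2\kappa-1})$ of an integer. The derivative $y'$ is bounded, and

$$y''=\frac{(\Phi_n'/\Phi_{n-1}')'+O(\delta)}{L^2\,\Phi_{n-1}'} .$$

Let $p\ge1$ bound the orders of the zeros in (H3). Apart from $O(L^{2-1/(2p)})$ values of $l$, we are left with $O(1)$ intervals on which $|y''|\gtrsim L^{-5/2}$.

We use two classical estimates (Kuipers & Niederreiter 1974). Van der Corput's lemma states that if $|g''|\ge\lambda$ on $[a,b]$, then

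$$\Big|\sum_{a\le l\le b} e^{2\pi ig(l)}\Big|\lesssim(|g'(b)-g'(a)|+1)(\lambda^{-1/2}+1).$$

It bounds $S_k=\sum_le^{2\pi iky(l)}$ by $O(k^{1/2}L^{5/4})$ for $k\le L^{1/2}$. The Erdős–Turán inequality states that the number of the $O(L^2)$ points $y(l)$ in an arc differs from its proportional share by $O(L^2/k_0+\sum_{k\le k_0}|S_k|/k)$. With $k_0=\lfloor L^{1/2}\rfloor$ it leaves $O(L^{3/2})$ contributing values of $l$.

The total area is $O(L^{2\kappa-2-1/(2p)})$, so (A2) holds for $\kappa<\min(1/10,1/(4p))$.

*The remainder and the initial data.* The changes of variable above, and the steady expression for $dt/ds$, have their first three derivatives bounded by powers of $L$ whose exponents do not depend on the flow or on $M$. Restoring the remainder and applying Gronwall's inequality on one arc gives

$$x_{n+1}=T_nx_n+e(x_n,t_n),\qquad t_{n+1}=t_n+\tau_n(x_n)+e'(x_n,t_n).$$

In $C^1$ we have $\tau_n=O(L^{C_0})$ and $e,e'=O(L^{C_0-2M})$, with $C_0$ an absolute constant. The second equation expresses $t_n$ as a function of $x_0,\dots,x_{n-1}$ whose derivatives sum to $O(L^{C_0+2})$. We therefore have (2.2) if $M\ge C_0+12$.

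By approximation in $L^1$ we may take the initial density to be smooth. Condition on the initial value of $s$, and let $x_0$ be the point at which the steady flow enters the next arc, absorbing the error of this first partial arc in $e_0$. The map to $x_0$ preserves area and its inverse has derivative $O(L^2)$, so the density of $x_0$ meets the conditions of Theorem 1.

Theorem 1 now applies. The slow time is $\tau=\int\mathcal T(h)\,du/m+o(1)$, and $H$ differs from $h_n$ by $O(\delta)$ on the $n$th arc. This change of time turns $\mathcal L$ into (3.3) and proves Theorem 2. ∎

### 3.3. *Liouvillian maps and biaxial unsteady spherical Couette flow*

A flow composed of successive stages can be made smooth by reparametrizing time within each stage. If the unperturbed rotation rate $\tilde\omega(I,t)$ then depends on time, with mean $\omega(I)$, the substitution $\theta\mapsto\theta-\int_0^t(\tilde\omega-\omega)\,dt$ restores the form (3.1). On the resonance, $\varepsilon F_0$ is simply the first-order increment of $I$ over one period. Theorem 2 therefore applies to the two-action maps (2.4) of CFP, which are compositions of three shears, whenever (H1)–(H3) hold.

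As an example, take $H=\frac12(I_1^2+I_2^2)$, $\omega=\nu H(I_1-1)$ with $\nu>0$, and

$$I_1'=I_1+\varepsilon I_2,\qquad I_2'=I_2+\varepsilon(\cos2\pi\theta-I_1'),\qquad\theta'=\theta+\omega(I').$$

On any compact interval of levels $h>\frac12$, (H1) holds for small $\nu$. There are two crossings, with $\beta_j=\pm\nu h\sqrt{2h-1}$, and the $f_j^0$ are non-zero sinusoids. With $\sec\zeta=\sqrt{2h}$ we find

$$\Phi_1=2\nu h(\tan\zeta-\zeta),\qquad\Phi_2=-2\pi\nu h-\Phi_1 .$$

Thus $\Phi_1'>0>\Phi_2'$, and their ratio is analytic and not constant. All the hypotheses hold, with $\mathcal T=2\pi$ and $D=\sqrt{2h-1}/(2\nu h)$.

We turn to the flow of CFP between two spheres. We take $\varepsilon=Re$, with the axis separation $\alpha$ a fixed multiple of $Re$. In spherical coordinates the actions are $r^3/3$ and $-\cos\vartheta$, and $\theta=\phi/2\pi$. Let $\varpi_1(r)$ and $\varpi_2(r)$ be the angular velocities in the two halves of the period $T$, so that $\omega=T(\varpi_1+\varpi_2)/4\pi$. Tilting an axisymmetric field produces harmonics of degree at most $k$ at order $\alpha^k$, so (H1) holds when $T$ is small.

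We normalize $H=P(r)\sin^2\vartheta\cos\vartheta$ as in their equation (3.28), and let $\mathcal T$ be the period of the motion $\dot r=\partial_\vartheta H/(r^2\sin\vartheta)$, $\dot\vartheta=-\partial_rH/(r^2\sin\vartheta)$. Suppose that $\omega(r_0)=0$ and $\varpi_1(r_0)\ne0$. On this shell, their equations (3.19)–(3.20) show that the first-order increment of $r$ is independent of $\phi$, while that of $\vartheta$ has the oscillating part

$$2\alpha\sin(\varpi_1T/4)\,\sin(\phi+\varpi_1T/4).$$

Hence (H2) holds on every stream line that crosses the shell transversally, at angles $\vartheta_\pm$ say, and the $f_j^0$ are non-zero sinusoids.

For the rest of (H3), consider a two-vortex flow in which $P$ has exactly double zeros at the walls and a single critical point between them, different from $r_0$. Suppose also that

$$\sum_{\text{walls}}r^2\,\omega\,|P''|^{-1/2}\ne0. \tag{3.4}$$

At the level $h_0$ of the stream line tangent to the shell, the phase of the short arc behaves like $|h-h_0|^{3/2}$, whereas $\Phi_1+\Phi_2$ is analytic. So neither $\Phi_j$ is constant, and $\Phi_2'/\Phi_1'$ can be constant only if $\Phi_1+\Phi_2$ is. In that case the integral of $\omega$ over $\{|H|<h\}$ in one hemisphere would be $O(h)$. By dominated convergence, however, it is asymptotic to a non-zero multiple of $h^{1/2}$ times the sum (3.4). By analyticity, (H3) therefore holds on every compact interval of crossing stream lines that avoids a discrete set of levels.

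On such an interval the limiting concentration $c(H,n)$ after $n$ periods obeys

$$\frac{\partial c}{\partial n}=\frac{\alpha^2}{\mathcal T}\frac\partial{\partial H}\Big(D_*\frac{\partial c}{\partial H}\Big),\qquad D_*=\frac{r_0^2\sin^2(\varpi_1(r_0)T/4)}{|\omega'(r_0)|}\sum_\pm\sin\vartheta_\pm\,|\partial_\vartheta H(r_0,\vartheta_\pm)|. \tag{3.5}$$

The Reynolds number has cancelled: a faster secondary flow makes crossings more frequent but reduces the variance of each jump in the same proportion. The coefficient vanishes when the two half-periods have equal rotation rates, in agreement with the cancellation of this resonance noted by CFP.

## 4. Transport in three-dimensional laminar flows

For the flows considered here, Theorem 2 turns the picture of resonance-induced dispersion into an asymptotic law. The time needed to leave a band of adiabatic surfaces, multiplied by $\varepsilon^2$, has a finite and non-zero limit in distribution. Particles starting in the interior leave through either boundary with positive probability, so for small $\varepsilon$ no invariant surface separates the two boundaries. The volume of fluid that stays in the band for ever tends to zero. None of this requires the flow to be ergodic, and small islands of regular motion may persist.

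Our result does not cover every two-action flow. We have excluded capture into resonance, and the diffusion is followed only up to separatrices and to levels at which (H2) or (H3) fails. For unsteady flows, (H1) allows a single resonance of low order. We have not evaluated the constant $M$, and we make no claim for the particular periods used in the figures of CFP. When several strong resonances are crossed, the phase of the forcing becomes a second fast angle in the crossing maps, and §2 would have to be extended to three dimensions. The windows of $L$ omitted from the Corollary, which contain the simplest accelerator modes of the standard map, also remain open.

Equation (3.5) has no adjustable constant. Its predictions, a dispersion rate quadratic in the axis separation and independent of the Reynolds number, could be tested in the flow between two spheres.

## References

Aldous, D. 1978 Stopping times and tightness. *Ann. Probab.* **6**, 335–340.

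Aubry, S., MacKay, R. S. & Baesens, C. 1992 Equivalence of uniform hyperbolicity for symplectic twist maps and phonon gap for Frenkel–Kontorova models. *Physica D* **56**, 123–134.

Blumenthal, A., De Simoi, J. & Zhang, K. 2020 Diffusion limit for a slow-fast standard map. *Commun. Math. Phys.* **374**; arXiv:1806.06398.

Blumenthal, A., Xue, J. & Young, L.-S. 2017 Lyapunov exponents for random perturbations of some area-preserving maps including the standard map. *Ann. Math.* **185**, 285–310.

Cartwright, J. H. E., Feingold, M. & Piro, O. 1996 Chaotic advection in three-dimensional unsteady incompressible laminar flow. *J. Fluid Mech.* **316**, 259–284; arXiv:chao-dyn/9504012, whose equation numbers we quote.

Dolgopyat, D. 2012 Repulsion from resonances. *Mém. Soc. Math. France* **128**.

Dolgopyat, D., Fayad, B. & Okunev, A. 2026 Long-time stochasticity for periodic iterations of random surface maps. arXiv:2610.42083.

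Ethier, S. N. & Kurtz, T. G. 1986 *Markov Processes: Characterization and Convergence*. Wiley.

Kipnis, C. & Varadhan, S. R. S. 1986 Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. *Commun. Math. Phys.* **104**, 1–19.

Kuipers, L. & Niederreiter, H. 1974 *Uniform Distribution of Sequences*. Wiley.

Mezić, I. 2001 Break-up of invariant surfaces in action–angle–angle maps and flows. *Physica D* **154**, 51–67.

Neishtadt, A. I. 1999 On adiabatic invariance in two-frequency systems. In *Hamiltonian Systems with Three or More Degrees of Freedom* (ed. C. Simó). Kluwer.

OpenAI 2026 Positive metric entropy for the standard map at large parameters. Preprint.

Piro, O. & Feingold, M. 1988 Diffusion in three-dimensional Liouvillian maps. *Phys. Rev. Lett.* **61**, 1799–1802.

Slijepčević, S. 2026 Positivity of metric entropy of the standard map at large parameters. arXiv:2611.09361.

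Vainchtein, D. L., Neishtadt, A. I. & Mezić, I. 2006 On passage through resonances in volume-preserving systems. *Chaos* **16**, 043123.

Vainchtein, D. L., Widloski, J. & Grigoriev, R. O. 2007 Resonant chaotic mixing in a cellular flow. *Phys. Rev. Lett.* **99**, 094501.
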